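\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\thbar}{\overline{\theta}}
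\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\h}{H}

\begin{document}
\title[Splitting fields of $X^n-X-1$ and automorphic forms]{Splitting fields of $X^n-X-1$ (for infinitely many $n$), prime decomposition and automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_p(f_n)$ be the number of roots of $f_n(X)=X^n-X-1$ in $\FF_p$. Serre expressed $N_p(f_n)$ through modular forms for $n\le 4$, and Khare, La Rosa and Wiese did so for $n=5$. We treat infinitely many $n$. Suppose that one of $n-1$, $n$ is a power of an odd prime $\ell$ and that the other is not squarefree. We show that the splitting field of $f_n$ is cut out by the projective mod~$\ell$ Galois representation of a cusp form over $\QQ$, and that $N_p(f_n)$ is given modulo $\ell$ by its Hecke eigenvalues. Over a cyclotomic field we prove such a reciprocity law for every odd prime power $n\ge5$.
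\end{abstract}

\maketitle

\section{Introduction}

Let $f_n(X)=X^n-X-1$, and let $N_p(f_n)$ be the number of its roots in $\FF_p$. In \cite{Ser03}, Serre asks how this number depends on the prime $p$.

The splitting field $K$ of $f_n$ has Galois group $S_n$. The discriminant of $f_n$ is $d_{f_n}=\pm(n^n-(1-n)^{n-1})$, which is prime to $n(n-1)$; see \cite[\S1]{KLW22}. If $\theta_n$ is the standard representation of $S_n$, then
\[ N_p(f_n)=1+\tr\theta_n(\Frob_p) \qquad (p\nmid d_{f_n}). \]
The problem is therefore to find an automorphic form that accounts for $\theta_n$, in characteristic $0$ or modulo a prime.

\subsection*{$n\le4$}
The group $S_n$ is soluble, and Serre writes $N_p(f_n)$ in terms of the coefficients of modular forms \cite[\S5]{Ser03}. He adds that for larger $n$ a link with modular forms or modular representations is predicted by the Langlands programme, but that none is known.

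\subsection*{$n=5$}
Khare, La Rosa and Wiese \cite{KLW22} give two answers. One uses $S_5\cong\mathrm{PGL}_2(\FF_5)$ and Serre's modularity conjecture, and expresses $N_p(f_5)$ modulo $5$ through a Katz modular form. The other follows Calegari \cite{Cal13} and uses the Asai transfer of an icosahedral Hilbert modular form. Both depend on a projective representation of $A_5$ of dimension $2$. For $n\ge7$ the group $A_n$ has no such faithful representation in any characteristic.

\subsection*{Larger $n$}
We extend the first answer to infinitely many $n$. Throughout, $q=\ell^a$ is a power of an odd prime $\ell$, and $n\ge5$ is either $q$ or $q+1$. Let $N$ be the even one of $n-1$ and $n$. The non-trivial irreducible constituent $\thbar_n$ of $\theta_n$ modulo $\ell$ has dimension $N-1$. Put
\[ u=q^{-q}\ \text{ if } n=q,\qquad u=-q^{-q}\ \text{ if } n=q+1, \]
and consider the variety
\[ Y:\quad x_1+\dots+x_N=1,\qquad x_1\cdots x_N=u, \]
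which is a member of the Dwork family in its toric form. For a prime $p\nmid n(n-1)d_{f_n}$ define the integer
\[ a_p=\#Y(\FF_p)-\frac{(p-1)^{N-1}+1}{p}. \]

\begin{theorem}\label{thm:Q}
Assume that $N$ is not squarefree. There is a self-dual cuspidal automorphic representation $\Pi$ of $\GL_{N-1}(\AAA_\QQ)$, cohomological of weight zero, with the following properties.
\begin{enumerate}[(a)]
\item For every prime $p\nmid n(n-1)d_{f_n}$, the representation $\Pi_p$ is unramified, the eigenvalue of the Hecke operator $T_p$ is $a_p$, and
\[ N_p(f_n)\equiv\begin{cases} 2+p\,a_p \bmod \ell&\text{if } n=q,\\ 1+a_p \bmod \ell&\text{if } n=q+1.\end{cases}\]
\item The mod $\ell$ Galois representation attached to $\Pi$ is a twist of $\thbar_n$. The kernel of its projectivisation is the absolute Galois group of $K$.
\end{enumerate}
\end{theorem}

One of $q\pm1$ is divisible by $4$, so every odd prime power $q\ge5$ yields at least one value of $n$. In particular, the theorem covers every prime $n\equiv1\bmod4$. Table~\ref{table} lists the first cases. For example, for $n=8$ one finds $a_3=13$, and $f_8$ has no root in $\FF_3$.

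\begin{table}[h]
\begin{tabular}{||l|ccccccccccccc||}
\hline
$n$ &5&8&9&12&13&17&18&19&20&24&25&28&29\\
$\ell$ &5&7&3&11&13&17&17&19&19&23&5&3&29\\
$N-1$ &3&7&7&11&11&15&17&17&19&23&23&27&27\\
\hline
\end{tabular}
\medskip
\caption{The cases $n\le30$ of Theorem~\ref{thm:Q}}\label{table}
\end{table}

For $n=q$, the hypothesis on $N$ can be dropped over a cyclotomic field.

\begin{theorem}\label{thm:cyc}
Let $n\ge5$ be any power of an odd prime $\ell$. Put $m=\ell$ if $\ell\ge5$ and $m=9$ if $\ell=3$. There is a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_{n-2}(\AAA_{\QQ(\zeta_m)})$ whose Galois representation modulo a prime $\lambda\mid\ell$ is the restriction of $\thbar_n$. Thus, for almost all primes $\fp$ of $\QQ(\zeta_m)$,
\[ N_\fp(f_n)\equiv 2+a_\fp(\Pi)\bmod\lambda, \]
where $a_\fp(\Pi)$ is the eigenvalue of $T_\fp$.
\end{theorem}

As in \cite{KLW22}, one may ask for the conjugacy class of $\Frob_p$, and not only for its number of fixed points. The next statement extends \cite[Corollary~1.3]{KLW22}, and has the same single exception.

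\begin{corollary}\label{cor}
In Theorem~\ref{thm:Q}, assume that $q=\ell$. For every prime $p\nmid n(n-1)d_{f_n}$, the Hecke polynomial of $\Pi$ at $p$, taken modulo $\ell$, and the class of $p$ modulo $\ell$ determine the cycle type of $\Frob_p$ in $S_n$, except that they do not separate $\ell$-cycles from the identity.
\end{corollary}

These are results in characteristic $\ell$. We do not prove that $\theta_n$ itself is automorphic, and we say nothing about those $n$ for which neither $n$ nor $n-1$ is an odd prime power. As far as we know, Theorem~\ref{thm:Q} gives the first reciprocity laws over $\QQ$ for $S_n$-extensions with $n$ unbounded. The potential automorphy theorems of \cite{BLGGT14,PT15} yield such laws only over an uncontrolled extension of $\QQ$.

\medskip
We now describe the proof, which has three steps.
\begin{enumerate}[(1)]
\item Counting the fixed points of an $\ell$-group shows that $\thbar_n$ is, up to twist, the reduction of the cohomology of $Y$. This cohomology is hypergeometric, with parameters $\frac1N,\dots,\frac{N-1}N$.
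\item Changing the parameters by fractions with $p$-power denominator does not change the reduction modulo $p$. A chain of such changes joins $Y$ to a representation with trivial reduction. The special value of $u$ makes the representations in the chain ordinary at the primes where this is needed.
\item A lifting theorem with no hypothesis on the residual image carries automorphy along the chain, starting from a symmetric power of an elliptic curve.
\end{enumerate}

The closest earlier work on (1) is that of Tsuzuki and Yamauchi \cite{TY20}. They relate quintic trinomials to the quintic Dwork family modulo $2$, and prove automorphy by reducing to $\GL_2$. Yamauchi \cite{Yam25} studies the congruence modulo $2$ in higher degree. The idea in (2) is due to Darmon \cite{Dar99}, in rank $2$.

For (3), the residually reducible lifting theorem of \cite{ANT20} does not apply, because we must allow $p=2$ and trivial reduction. Thorne \cite{Tho26} proves in rank $2$ that a representation close enough to a modular one is modular, with a bound that is uniform under suitable extensions of the base field; see also \cite{DT26}. We borrow this idea of uniformity, and replace closeness by a family obtained from an embedding problem. The lifting of that family is modelled on \cite{FKP21}, and the treatment of Taylor--Wiles places on Pan's method as adapted in \cite{NT23}. The level lowering in \S\ref{ssec:level} combines ideas of \cite{SW01} and \cite{Sho18}. Lemma~\ref{lem:newton} extends a theorem of Sperber \cite{Spe80} by the method of Wan \cite{Wan93}; for characters of order dividing $p-1$, see \cite{QX23}.

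\section{Certain embedding problems and a lifting theorem}\label{sec:lift}

In this section $p$ is any prime, $d\ge2$, and $F$ is an imaginary CM field with maximal totally real subfield $F^+$. We fix $\Qbar_p\cong\mathbb{C}$ and use the conventions of \cite{BLGGT14}. Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We write $\rhobar$ for the semisimplified reduction of $\rho$.

We call a continuous, almost everywhere unramified $\rho:G_F\to\GL_d(\Qbar_p)$ \emph{polarised} if there is a perfect symmetric pairing with
\[ \langle\rho(g)x,\rho(cgc)y\rangle=\epsilon^{1-d}(g)\langle x,y\rangle, \]
where $c$ is a complex conjugation. The pairing extends $\rho$ to a homomorphism $G_{F^+}\to\cG_d(\Qbar_p)$ with multiplier $\mu=\epsilon^{1-d}\delta_{F/F^+}^d$, where $\cG_d$ is the group of \cite[\S2.1]{CHT08}.

A \emph{cusp form} over $F$ will mean a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_d(\AAA_F)$. Its Galois representation $\rho_\pi$ is polarised, and satisfies local-global compatibility, including monodromy, at all finite places (\cite[Theorem~2.1.1]{BLGGT14}, \cite{Car14}). A \emph{soluble} extension is a tower of cyclic extensions. Automorphy can be checked over any soluble CM extension over which the representation stays irreducible \cite[Lemma~2.2.2]{BLGGT14}.

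We need three more definitions.
\begin{itemize}
\item $\rho$ is \emph{ordinary} if, for each $v\mid p$, it is upper triangular on an open subgroup of $G_{F_v}$, with de Rham diagonal characters whose Hodge--Tate weights increase strictly at every embedding.
\item The \emph{type} of $\rho$ at a finite place is the partition of $d$ given by the Jordan blocks of the monodromy operator. A partition \emph{refines} another if it is obtained by subdividing the parts of the latter.
\item $\rho$ is \emph{large} if $\rho(G_{F(\mu_{p^\infty})})$ is irreducible, the elements with $d$ distinct eigenvalues are Zariski dense in this group, and $\epsilon$ has infinite image on the kernel of $\ad\rho$.
\end{itemize}

\begin{lemma}\label{lem:large}
A semisimple de Rham representation which has type $(d)$ at some place is large over every finite extension of $F$.
\end{lemma}

\begin{proof}
The Zariski closure $G$ of the image is reductive, and its Lie algebra contains a regular nilpotent matrix. It therefore contains a principal $\mathfrak{sl}_2$, which acts irreducibly. Such subalgebras are conjugate under $G^\circ$. By Schur's lemma, $G$ is then contained in the product of the scalars and the derived group of $G^\circ$. This derived group is connected, semisimple and irreducible, and contains elements with distinct eigenvalues. The three conditions follow.
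\end{proof}

\begin{theorem}\label{thm:lift}
Let $\rho:G_F\to\GL_d(\Qbar_p)$ be polarised, ordinary and large. Suppose that there is a cusp form $\pi$ of weight zero over $F$ such that
\begin{enumerate}[(i)]
\item $\rhobar_\pi\cong\rhobar$;
\item $\rho_\pi$ has type $(d)$ at every place above $p$;
\item at every other finite place, the type of $\rho$ refines that of $\rho_\pi$.
\end{enumerate}
Then $\rho$ is automorphic.
\end{theorem}

The proof occupies the rest of this section. We often replace $F$ by a soluble CM extension with prescribed completions at finitely many places \cite[Lemma~4.1.2]{CHT08}. In these preliminary extensions we keep the image of $\rho\oplus\epsilon$ unchanged, by requiring linear disjointness from a suitable finite extension. Thus $\rho$ stays large.

We may assume that $F/F^+$ is unramified at all finite places and that $4\mid[F^+:\QQ]$. Let $\mathbf G$ be the unitary group in $d$ variables over $F^+$ which is compact at infinity and quasi-split at all finite places. We pass between $\mathbf G$ and $\GL_d/F$ by \cite[Corollaire~5.3, Th\'eor\`eme~5.4]{Lab11}. Above each split place of $F^+$ that we use, we fix a place of $F$ and denote it by the same letter.

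\subsection{Lowering the level}\label{ssec:level}

\begin{lemma}\label{lem:level}
After a soluble base change, we may assume that the types in (iii) are equal.
\end{lemma}

\begin{proof}
Since $F\cap\QQ(\mu_{p^\infty})$ does not change, there is a fixed $e$ such that $p^e$ kills every element of $p$-power order in $\GL_d(F)$. After a base change there is a finite set $S$ of split places of $F^+$ with the following properties. It contains the places above $p$, and at least one other place at which $\rho$ is unramified. Both $\rho$ and $\pi$ are unramified outside $S$. For $v\in S$, the representation $\pi_v$ has Iwahori-fixed vectors, and $q_v\equiv1\bmod p^{e+d}$ if $v\nmid p$. Finally, by a quadratic base change split at $S$, the places of $S$ come in pairs with the same local data.

For $v\in S$, let $\lambda=(\lambda_1,\dots,\lambda_s)$ be the type of $\rho$ if $v\nmid p$, and $(d)$ if $v\mid p$. Let $T_v=\prod_i\FF_{q_v^{\lambda_i}}^\times\subset\GL_d(\FF_{q_v})$. Given characters $\theta_i$ of $\FF_{q_v}^\times$, let $R_v(\theta)$ be the Deligne--Lusztig virtual representation \cite{DL76} attached to the character $\prod_i\theta_i\circ\mathrm{Norm}$ of $T_v$. For an admissible representation $\Pi_v$ of $\GL_d(F_v)$ put
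\[ m_v(\theta,\Pi_v)=(-1)^{d-s}\langle R_v(\theta),\Pi_v^{K_1}\rangle, \]
where $K_1$ is the first congruence subgroup.

Taking $K_1$-invariants commutes with parabolic induction, and all constituents of $R_v(\theta)$ lie in the principal series. So for irreducible generic $\Pi_v$ we have $m_v=0$ unless $\Pi_v$ is induced from $\bigotimes_j\St_{\nu_j}(\chi_j)$ with tame characters $\chi_j$. In that case, by the Mackey formula, $m_v$ is the number of maps $f$ from the parts of $\lambda$ to those of $\nu$ such that
\begin{equation}\label{eq:mackey}
 \sum_{f(i)=j}\lambda_i=\nu_j \quad\text{and}\quad \chi_{f(i)}\text{ extends }\theta_i .
\end{equation}

Let $H=\prod_{v\in S}\GL_d(\FF_{q_v})$. Consider the $p$-adically integral forms on $\mathbf G$ of weight zero, of level $K_1$ at $S$ and hyperspecial elsewhere. They form a permutation module for $H$, whose stabilisers are images of finite subgroups of $\mathbf G(F^+)$. Its localisation $\mathcal A$ at the maximal ideal of the Hecke algebra given by $\rhobar$ is a direct summand. Let $m(\theta)$ be the sum of $\prod_v m_v(\theta,\Pi_v)$ over the automorphic representations $\Pi$ which contribute to $\mathcal A$, counted with multiplicity. Up to a sign independent of $\theta$, it equals $\langle\bigotimes_vR_v(\theta),\mathcal A\rangle_H$.

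We always take $\theta=1$ at the places $v\mid p$. There $T_v$ is elliptic, so $m_v$ vanishes on properly induced representations. Hence $m_v\neq0$ forces $\Pi_v$ to have the cuspidal support of a twist of $\St_d$. Being unitary, $\Pi_v$ is then a twist of $\St_d$ or a character \cite{Cas74}. In the first case the base change of $\Pi$ is cuspidal, hence generic, and $\Pi$ contributes a non-negative amount. In the second case $\Pi$ is a character, by strong approximation. It contributes a non-negative amount because the signs $(-1)^{d-s}$ occur in pairs. By (ii), (iii) and \eqref{eq:mackey}, the descent of $\pi$ contributes positively to $m(1)$. So $m(1)>0$.

At each $v\nmid p$ in $S$, now choose the $\theta_i$ to be distinct $p^e$-th powers of characters of $p$-power order. By Green's theorem \cite[(19.27)]{CR81}, the character of $\mathcal A$ vanishes at $h\in H$ unless $p^e$ kills the $p$-part of $h$. At such $h$, the Deligne--Lusztig character formula shows that $\bigotimes R_v(\theta)$ and $\bigotimes R_v(1)$ agree. Hence $m(\theta)=m(1)>0$.

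A representation $\Pi$ contributing to $m(\theta)$ is not a character, because $\lambda=(1^d)$ at some place. So its base change is a cusp form of type $(d)$ above $p$. At the other places of $S$ the map $f$ in \eqref{eq:mackey} must be bijective, so the type is $\lambda$.
\end{proof}

\subsection{Lattices and an embedding problem}

\begin{lemma}\label{lem:lattice}
Let $\rho_0,\rho_1$ be polarised with $\rhobar_0\cong\rhobar_1$. After conjugation, their extensions to $G_{F^+}$ take values in $\cG_d(\overline{\ZZ}_p)$ and have the same reduction.
\end{lemma}

\begin{proof}
The midpoint, in the building, of a stable lattice and its dual is a stable self-dual lattice over $\overline{\ZZ}_p$. In its reduction choose a maximal stable subspace $W$ on which the pairing vanishes, and a composition series of $W$. Rescale an adapted basis by elements of small valuation, using inverse factors on dual vectors. This gives a stable self-dual lattice whose reduction is the orthogonal sum of $W^\perp/W$ and the hyperbolic space on the semisimplification of $W$.

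The pairing is non-degenerate on every stable subspace of $W^\perp/W$, so this space is an orthogonal sum of irreducibles. No two of them are isomorphic, since otherwise the pairing would vanish on the graph of a suitable isomorphism. They are therefore the conjugate self-dual constituents of odd multiplicity, and each has a unique pairing up to isometry. So the reduction, with its pairing, is determined by $\rhobar_i$.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $L$ be totally real, and let $T$ be a finite set of places of $L$ containing the infinite ones. Let
\[ 1\to V\to\Gamma\to G_{L,T}\to1 \]
be an extension by a finite $p$-group, and for $v\in T$ let $s_v:G_{L_v}\to\Gamma$ lift the natural map. Then there are a totally real soluble extension $L'/L$, in which $T$ splits completely, and a lift $s:G_{L'}\to\Gamma$ of the natural map, such that
\begin{enumerate}[(a)]
\item $s$ is unramified outside $T$;
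\item on each decomposition group $\gamma G_{L_v}\gamma^{-1}$ with $v\in T$, the map $s$ is the transport of $s_v$ by some lift of $\gamma$ to $\Gamma$;
\item $s$ surjects onto a given finite quotient of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each element of the finite quotient, add to $T$ a place with an unramified $s_v$ that sends Frobenius to this element. Then (c) follows from (b), by Jordan's theorem that a proper subgroup misses a conjugacy class. By induction we may assume that $V$ is elementary abelian. Let $V^*$ be its Cartier dual.

Choose a cyclic extension $L_1/L$ of degree $p$ which is split at $T$ and linearly disjoint from $L(V^*)$. A class in $\h^1(L_1,V^*)$ which is trivial at almost all places is inflated from $\Gal(L_1(V^*)/L_1)=\Gal(L(V^*)/L)$. It is therefore a restriction from $L$, and its corestriction to $L$ is zero. By Poitou--Tate duality \cite[(8.6.7), (9.2.2)]{NSW08}, restriction from $L$ to $L_1$ then kills the locally trivial classes of $\h^2(L,V)$. It also kills the cokernel of $\h^1(L,V)\to\bigoplus_{v\in T}\h^1(L_v,V)$.

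The obstruction to the existence of $s$ is locally trivial, so one such extension gives a lift. Over a second one we can adjust the lift so that (b) holds. A last soluble extension, split at $T$, removes the ramification outside $T$.
\end{proof}

\subsection{A family joining the two representations}\label{ssec:family}

Take $\pi$ as in Lemma~\ref{lem:level}, and put $\rho_0=\rho_\pi$ and $\rho_1=\rho$. The form $\pi$ is ordinary, because it has weight zero and is Steinberg above $p$ \cite[\S5]{Ger19}. By Lemma~\ref{lem:lattice} we have $r_0,r_1:G_{F^+}\to\cG_d(\cO)$ with $r_0\equiv r_1\bmod\varpi$. Here $\cO$ is the ring of integers of a finite extension $E/\QQ_p$, with uniformiser $\varpi$. We take $E$ large; in particular it contains the eigenvalues of all $\rho_i(g)$.

Let $S$ be a finite set of split places, containing those above $p$ and at least one more, outside which the $r_i$ are unramified. For a place $w$, we write $\phi_w$ for a Frobenius lift and $t_w$ for a generator of tame inertia.

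\begin{proposition}\label{prop:family}
After a soluble base change over which $\rho_1$ stays irreducible, there exist
\begin{itemize}
\item a complete Noetherian local $\cO$-algebra $B$ which is a domain, with two points $x_0,x_1:B\to\cO$; we put $J=\ker x_0\cap\ker x_1$;
\item characters $\chi_{v,1},\dots,\chi_{v,d}:G_{F_v}\to B^\times$ for $v\mid p$, which specialise at $x_i$ to the ordinary characters of $\rho_i$, these being algebraic on inertia;
\item elements $\gamma_1,\dots,\gamma_t\in G_{F(\mu_{p^\infty})}$ such that each $\rho_i(\gamma_j)$ has distinct eigenvalues;
\end{itemize}
with the following property. For each $M\ge1$ there are a set $Q_M=\{w_1,\dots,w_t\}$ of split places outside $S$, with $q_{w_j}\equiv1\bmod p^M$ and $\Frob_{w_j}\to\gamma_j$ in $G_{F,S}$ as $M\to\infty$, and a homomorphism
\[ r_M:G_{F^+,S\cup Q_M}\to\cG_d(B/\varpi^MJ) \]
with multiplier $\mu$, which specialises to $r_i$ at $x_i$ and satisfies:
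\begin{enumerate}[(a)]
\item at $v\mid p$, it is conjugate to an upper triangular representation with diagonal $(\chi_{v,i})_i$;
\item at $w\in Q_M$, it is tame, $r_M(t_w)=1+b_w\,r_M(\phi_w)$ with $b_w\in2pJ$, and the characteristic polynomial of $r_M(\phi_w)$ splits into linear factors.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: local families.} Let $T$ be a variable. Since $\SL_d(E)$ and $\SL_d(\cO)$ are generated by elementary matrices, any two of their elements are the values at $T=0,1$ of an element of $\SL_d(E[T])$, respectively $\SL_d(\cO[T])$. We make a base change so that the assumptions in the next two paragraphs hold.

Let $v\in S$ with $v\nmid p$. The two types agree, so we may assume that there is $g_v\in\SL_d(E[T])$ with $g_v(0)=1$ such that $\rho_0$ and $g_v(1)^{-1}\rho_1g_v(1)$ are unipotent and equal on inertia. We may also assume that both are trivial on $G_{F_v}$ modulo a high power of $\varpi$. Keep the action of inertia, interpolate the two Frobenius matrices linearly in $T$, and conjugate by $g_v(T)$. The tame relation is linear in Frobenius. So we obtain a family $r_v$ which sends $\phi_v$ and $t_v$ into $1+\varpi M_d(\cO[T])$.

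Let $v\mid p$. We may assume that $\mu_{2p}\subset F_v$ and $[F_v:\QQ_p]\ge d^2$. We may also assume that $\rho_i=g_v(i)b_ig_v(i)^{-1}$ on $G_{F_v}$, where $g_v\in\SL_d(\cO[T])$ and $b_i\equiv1\bmod\varpi$ is upper triangular, with diagonal characters that are algebraic on inertia and have torsion-free image. The maximal pro-$p$ quotient of $G_{F_v}$ has $g=[F_v:\QQ_p]+2$ generators and the single relation
\[ y_1^{p^s}[y_1,y_2]\cdots[y_{g-1},y_g]=1 \]
by Demushkin's theorem \cite[\S7.5]{NSW08}. Let $R_v$ classify the upper triangular lifts of the trivial representation in which $y_1$ is unipotent. It is the quotient of a power series ring over $\cO$ by $d(d-1)/2$ equations. These equations have surjective differential at any point where no two diagonal characters agree on all of $y_3,\dots,y_g$. The remaining locus has codimension $g-2$ in the power series ring, and hence at least $2$ in $R_v$.

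It follows that $R=\widehat\bigotimes_{v\mid p}R_v$ is a complete intersection which is regular in codimension one. So $R$ is a normal domain. Let $r_v$ be the universal lift over $R_v$, conjugated by $g_v(T)$.

At a real place, $r_0(c_v)$ and $r_1(c_v)$ are given by congruent symmetric matrices. We interpolate them linearly to define $r_v$.

By largeness and Lemma~\ref{lem:large}, there are $\sigma_1,\dots,\sigma_s\in G_{F(\mu_{p^\infty})}$ whose images under each $\rho_i$ have distinct eigenvalues and span $M_d(E)$. There is also $\sigma_0\in G_F$ such that both $\rho_i(\sigma_0)$ are scalar and $\epsilon(\sigma_0)\ne1$. Indeed, $\epsilon$ has infinite image on $\ker\ad\rho_1$, while the image of this normal subgroup under $\ad\rho_0$ has semisimple Lie algebra. Put $\Sigma_j=(1-T)\rho_0(\sigma_j)+T\rho_1(\sigma_j)$ for $0\le j\le s$.

\emph{Step 2: the rings.} Let $a_1=\varpi,a_2,\dots$ generate $\fm_R$, and let $D\ge1$ bound the degrees in $T$ of the above matrices. Let
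\[ X\subset(\operatorname{Spf}R)^{\mathrm{rig}}\times\AAA^1 \]
be defined by $|a_iT^D|<1$ for all $i$. The first factor is normal and connected \cite[\S2]{Con99}, and $X$ is fibred in discs over it. So $X$ is normal and connected. It has points $x_0,x_1$, with $T=0,1$, at which the families specialise to $r_0,r_1$.

Let $A\subset\cO(X)$ be the ring of power series over $R$ in the $a_iT^j$, $j\le D$. It is complete Noetherian local, and all $r_v$ and $\Sigma_j$ are defined over it. Let $J_A$ be the kernel of $(x_0,x_1):A\to\cO\times\cO$. Since $\varpi T\in A$, the pair $(r_0,r_1)$ takes values in $\cG_d(A/J_A)$.

Choose $\delta\in A$, non-zero at $x_0$ and $x_1$, which is divisible by the discriminants of $\Sigma_1,\dots,\Sigma_s$ and satisfies $\delta M_d(A)\subset\sum_{j\ge1}A\Sigma_j$. The connected normal space $X\setminus\{\delta=0\}$ is exhausted, as $C\to\infty$, by the open subspaces on which $|\varpi^C/\delta|<1$ and $|y^C/\varpi|<1$, where $y$ runs through generators of $\fm_A$. So for some $C$ the points $x_0,x_1$ lie on one component $U$ of such a subspace.

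Let $B\subset\cO(U)$ be the ring of power series over $A$ in $\varpi^C/\delta$ and the $y^C/\varpi$. It is a domain, because $U$ is normal and connected. Enlarge $B$ by adjoining the eigenvalues of the $\Sigma_j$, and extend $x_0,x_1$. We now have
\begin{equation}\label{eq:span}
 \varpi^CM_d(B)\subset\sum_{j\ge1}B\Sigma_j,\qquad \operatorname{disc}\Sigma_j\mid\varpi^C\quad(j\ge1).
\end{equation}
Choose $c$ such that $2p\,\varpi^C(\epsilon(\sigma_0)-1)$ divides $\varpi^c$, and put $k=2c+1$ and $m_0=4c+1$. Choose $h$ with $\fm_A^hB\subset\varpi^{m_0}B$. It is essential that these constants are fixed before the next base change.

\emph{Step 3: a first approximation.} Let $\Gamma$ be the group of pairs
\[ (g,\sigma)\in\cG_d\big(A/(\fm_A^h\cap J_A)\big)\times G_{F^+,S} \]
such that $g$ has multiplier $\mu(\sigma)$ and lifts $(r_0,r_1)(\sigma)$. It is an extension of $G_{F^+,S}$ by a finite $p$-group. Apply Lemma~\ref{lem:embed} with the local lifts $r_v$. The image of $\Gamma$ in $\cG_d(A/\fm_A^h)\times\ZZ_p^\times$ under $(g,\epsilon(\sigma))$ has open Frattini subgroup, so we may require surjectivity onto this image.

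Replace $F^+$ by the field so obtained, and transport each $r_v$ to the places above $v$ by the conjugations in Lemma~\ref{lem:embed}(b), lifted to $A$. Since $\varpi^{m_0}B\cap J=\varpi^{m_0}J$, we get
\[ r:G_{F^+,S}\to\cG_d(B/\varpi^{m_0}J), \]
which lifts $(r_0,r_1)$ and agrees with $r_v$ at each $v\in S\cup\infty$. By surjectivity, we can replace the $\sigma_j$ by elements of the new $G_F$ with the same values $\epsilon(\sigma_j)$ and with image $\Sigma_j$ modulo $\fm_A^h$. In particular, $\rho_1$ is still irreducible, by \eqref{eq:span}.

\emph{Step 4: the auxiliary places.} Let $W=M_d(J/\varpi^kJ)$, with the adjoint action of $r$, and let $W^*=W^\vee(1)$ be its discrete dual. Let $L/F$ be the finite extension cut out by the projective representation modulo $\fm_A^h$. All cocycles $G_{F^+,S}\to W^*$ factor through a single finite quotient $\overline G$, because $L(\mu_{p^k})$ has only finitely many abelian extensions of exponent dividing $p^k$ unramified outside $S$. We take $\overline G$ to surject onto $\Gal(L(\mu_{p^k})/F^+)$.

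Among the elements $\sigma_j\tau$, with $j\ge1$ and $\tau\in G_{L(\mu_{p^\infty})}$, choose $\gamma_1,\dots,\gamma_t$ representing all their images in $\overline G$. Modulo $\varpi^{m_0}$, each $r(\gamma_i)$ is a unit multiple of some $\Sigma_j$. So $\rho_0(\gamma_i)$ and $\rho_1(\gamma_i)$ have distinct eigenvalues. Choose $Q_M$ by Chebotarev's theorem, as in the statement and with $\Frob_{w_i}=\gamma_i$ in $\overline G$.

Define local conditions in $\h^1(F_v^+,W)$ as follows. At $v\in S\cup\infty$ take $\cL_v=0$. At $w\in Q_M$, let $\cL_w$ consist of the classes of the cocycles that send $t_w$ into $J\cdot r(\phi_w)$. We claim that $\varpi^c$ kills the dual Selmer group.

Let $z$ be a cocycle representing a dual Selmer class. As $\cL_w$ contains the unramified classes, $z$ is unramified at $Q_M$. Local duality then says that $z(\gamma_i)$ annihilates $J\cdot r(\gamma_i)$. Now $z(\sigma_j\tau)=z(\sigma_j)+\sigma_jz(\tau)$, and $\sigma_j$ fixes $J\Sigma_j\subset W$. So $z(\tau)$ annihilates $J\Sigma_j$ for all $j\ge1$ and all $\tau\in G_{L(\mu_{p^\infty})}$. By \eqref{eq:span}, the class of $\varpi^Cz$ is inflated from $\Gal(L(\mu_{p^\infty})/F^+)$. In this group $\sigma_0$ is central, and it acts on $W^*$ by $\epsilon(\sigma_0)$. Hence $\epsilon(\sigma_0)-1$ kills the class of $\varpi^Cz$, and the claim follows.

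By Poitou--Tate duality, applied to the finite quotients of $W$, the element $\varpi^c$ therefore kills both the locally trivial classes in $\h^2(G_{F^+,S\cup Q_M},W)$ and the cokernel of
\begin{equation}\label{eq:coker}
 \h^1(G_{F^+,S\cup Q_M},W)\to\bigoplus_{v\in S\cup\infty\cup Q_M}\h^1(F_v^+,W)/\cL_v .
\end{equation}

\emph{Step 5: successive approximation.} Call a homomorphism $G_{F^+,S\cup Q_M}\to\cG_d(B/\varpi^mJ)$ with multiplier $\mu$ \emph{admissible of level $m$} if the following hold. It is congruent to $r$ modulo $\varpi^kJ$. At $v\in S\cup\infty$ it is conjugate to $r_v$ under $1+M_d(J)$. At $w\in Q_M$ it is tame and sends $(\phi_w,t_w)$ to $(\Phi,1+b\Phi)$ with $b\in\varpi^kJ$. Thus $r$ is admissible of level $m_0$.

A local representation satisfying one of these conditions lifts to one of any level up to $M+k$. At $w\in Q_M$ we may lift $\Phi$ and $b$ arbitrarily, since $(1+b\Phi)^{q_w-1}\equiv1$ modulo $(q_w-1)b$.

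Suppose given an admissible homomorphism of level $m$, with $m_0\le m<M$. For each $j\ge k$, the kernel of reduction from level $j+k$ to level $j$ is identified with $W$. The natural map from this kernel for $j$ to the kernel for $j-c$ is multiplication by $\varpi^c$.

The obstruction to lifting from level $m$ to level $m+k$ is locally trivial. By Step 4, the reduction to level $m-c$ therefore lifts to level $m-c+k$. Comparing this lift with admissible local lifts gives an element of the target of \eqref{eq:coker}. Reduction to level $m-2c+k=m+1$ multiplies this element by $\varpi^c$, so a global cocycle corrects it. Changing $(\Phi,1+b\Phi)$ by a cocycle in $\cL_w$ preserves its shape, because $b\in\varpi^kJ$. As $m-2c\ge k$, the result is admissible of level $m+1$.

We thus reach level $M$. The characteristic polynomials in (b) split by Hensel's lemma, using \eqref{eq:span} and $k>2C$.
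\end{proof}

\subsection{Automorphy}

We use Hida theory for $\mathbf G$ (\cite[\S2]{Ger19}; for $p=2$ see also \cite[\S5]{BCGP25}). Fix a sufficiently small tame level, hyperspecial outside $S$, at which the descent of $\pi$ occurs. For $w\in Q_M$, let $\Delta_w$ be the maximal $p$-quotient of $(\FF_{q_w}^\times)^d$. At $w$, take as level the kernel of the map from the Iwahori subgroup to $\Delta_w$.

The dual $H_M$ of the ordinary $p$-adic forms of this level is finite free over $S_M=\Lambda[\prod_w\Delta_w]$, where $\Lambda$ is the Iwasawa algebra of the pro-$p$ part of the compact diagonal torus at $p$. Let $\fq_i$ be the kernel of the map $S_M\to\cO$ given by the weight of $\rho_i$ and the trivial character of $\prod\Delta_w$. By the control theorem, $(H_M/\fq_i)[1/p]$ is dual to the classical ordinary forms of that weight, with Iwahori level at $Q_M$ and pro-$p$ Iwahori level at $p$.

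At $w\in Q_M$ the torus gives commuting Hecke operators $\beta_{w,i}$ and $\delta_{w,i}\in\Delta_w$, for $1\le i\le d$; see \cite[\S2.2]{ACC23}. On an irreducible representation, the joint generalised eigenvalues of $(\beta_{w,i},\delta_{w,i})_i$ are orderings of the pairs of eigenvalues of $(\phi_w,t_w)$ on the semisimplified parameter.

Let $\TT_M\subset\mathrm{End}(H_M)$ be the $S_M$-algebra generated by these operators, the unramified Hecke operators and the operators $U_p$. It carries a conjugate self-dual determinant of $G_{F,S\cup Q_M}$ in the sense of \cite{Che14}, and ordinary characters $\chi_{v,i}$ for $v\mid p$. Put
\[ D_w=\prod_{i\ne j}(\beta_{w,i}-\beta_{w,j})(\beta_{w,i}-q_w\beta_{w,j}),\qquad
 E_{w,i}(X)=D_w\prod_{j\ne i}\frac{X-\beta_{w,j}}{\beta_{w,i}-\beta_{w,j}}. \]
The latter is a polynomial in $X$ and the $\beta_{w,j}$. For $g\in G_F$ and $g_i\in G_{F_v}$ with $v\mid p$, we have
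\begin{align}
 &\tr\big(g\,(g_1-\chi_{v,1}(g_1))\cdots(g_d-\chi_{v,d}(g_d))\big)=0,\label{eq:ord}\\
 &\det(X-\phi_w)=\textstyle\prod_i(X-\beta_{w,i}),\label{eq:beta}\\
 &D_w\tr\big(g(t_w-1)\big)=\textstyle\sum_i(\delta_{w,i}-1)\tr\big(gE_{w,i}(\phi_w)\big).\label{eq:tw}
\end{align}
It suffices to check these on classical automorphic representations, where they follow from local-global compatibility. For \eqref{eq:tw}, note that $D_w$ is central, so it acts by a scalar. If the scalar is non-zero, there is no monodromy at $w$ and the identity is Lagrange interpolation. To cover the other case, we multiply $D_w$ and $E_{w,i}$ by a further factor $D_w$, without changing the notation; both sides then vanish.

Put $B_M=B/\varpi^MJ$. The same data exist over $B_M$: take the determinant of $r_M$, the characters $\chi_{v,i}$, the eigenvalues $\beta_{w,i}$ of $r_M(\phi_w)$, and $\delta_{w,i}=1+b_w\beta_{w,i}$. This makes $B_M$ an $S_M$-algebra in which \eqref{eq:ord}--\eqref{eq:tw} hold. The specialisation of these data at $x_0$ is a system of eigenvalues occurring in $\pi$. We localise $\TT_M$ and $H_M$ at the corresponding maximal ideal.

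Let $P_M\subset\TT_M\times B_M$ be the closed $S_M$-subalgebra generated by the coefficients of the determinant, the values of the $\chi_{v,i}$, and the $\beta_{w,i}$. It is a local ring which acts on $H_M$ and has the two points $x_0,x_1$.

\begin{lemma}\label{lem:cot}
The ring $P_M$ is Noetherian. If $\fp_0=\ker(x_0:P_M\to\cO)$, then $\Omega_M=\fp_0/(\fp_0^2+\fq_0P_M)$ is finite, of order bounded independently of $M$.
\end{lemma}

\begin{proof}
The determinant factors through the Galois group of the maximal pro-$p$ extension, unramified outside $S\cup Q_M$, of the field cut out by $\rhobar$ \cite[\S3]{Che14}. As $\#Q_M$ is fixed, this group has a bounded number of generators. So $P_M$ is a quotient of a power series ring in a bounded number of variables; cf.\ \cite[\S2]{NT23}. It remains to bound the exponent of $\Omega_M$.

Let $P$ be the universal ring for a conjugate self-dual determinant of $G_{F,S}$ lifting that of $\rhobar$, together with unramified deformations of the characters $x_0(\chi_{v,i})$, subject to \eqref{eq:ord}. We claim that its cotangent module at $x_0$ is finite.

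Since $\rho_0$ is absolutely irreducible, an $E$-valued tangent vector gives a class in $\h^1(G_{F^+,S},\ad r_0)[1/p]$. By \eqref{eq:ord}, the corresponding self-extension of $\rho_0$ has at each $v\mid p$ a stable filtration on whose graded pieces inertia acts by $1,\epsilon^{-1},\dots,\epsilon^{1-d}$, starting from the subspace. It is therefore semistable \cite{PR94}. As $\pi$ is generic, $\h^1_g=\h^1_f$ at every place \cite[\S1]{NT23}. So the class lies in $\h^1_f(F^+,\ad\rho_\pi)$, which vanishes for any cusp form with a Steinberg component \cite[Theorem~A]{NT23}. By \eqref{eq:ord} the characters do not deform either. This proves the claim.

Now let $\partial:P_M\to E/\cO$ be a continuous derivation at $x_0$ which kills $S_M$. The numbers $x_0(D_w)$ have bounded valuation, because the $\rho_0(\gamma_j)$ have distinct eigenvalues. (We discard finitely many $M$.) By \eqref{eq:tw}, a bounded multiple of $\partial$ kills every $\tr(g(t_w-1))$. By conjugate self-duality, the same holds at the conjugate places. By Newton's identities, after a further multiplication by $d!$ the deformed determinant is unramified at $Q_M$. So a bounded multiple of $\partial$ defines a derivation of $P$.

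By the claim, a bounded multiple of $\partial$ then kills the determinant and the characters. By \eqref{eq:beta}, a bounded multiple also kills the $\beta_{w,i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We first construct a $P_M$-linear map $\lambda_M:H_M\to P_M$ whose image is not too small at $x_0$. Let $\mathcal I$ be the kernel of multiplication $P_M\widehat\otimes_{S_M}P_M\to P_M$. Its Fitting ideal annihilates $\mathcal I$, and maps under $(x_0,x_0)$ onto the Fitting ideal of $\Omega_M$. By Lemma~\ref{lem:cot} there is thus an element $e_M$ with $e_M\mathcal I=0$, such that $e_M(x_0,x_0)$ has bounded valuation.

The form $\pi$ gives a primitive vector $\bar y\in H_M/\fq_0$ killed by $\fp_0$. Lift it to $y\in H_M$. As $H_M$ is free, there is an $S_M$-linear map $\varphi:H_M\to S_M$ with $\varphi(y)\equiv1\bmod\fq_0$. Put
\[ \lambda_M(y')=(1\otimes\varphi)\big(e_M(1\otimes y')\big)\qquad(y'\in H_M). \]
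This map is $P_M$-linear because $e_M\mathcal I=0$, and $x_0(\lambda_M(y))=e_M(x_0,x_0)$. Let $I_M\subset B$ be the preimage of the ideal of $B_M$ generated by $\lambda_M(H_M)$.

Suppose that $\rho_1$ is not automorphic. Only finitely many systems of eigenvalues in $H_M/\fq_1$ come from representations unramified at $Q_M$, and they lie in a finite set independent of $M$. So there is a fixed polynomial $f$ in traces, with coefficients in $\cO$, which vanishes on all of them and satisfies $x_1(f)\ne0$. An irreducible representation with Iwahori-fixed vectors on which $D_w\ne0$ is an unramified principal series. Hence $f_M=f\prod_{w\in Q_M}D_w$ kills $H_M/\fq_1$. Also, $x_1(f_M)$ has bounded valuation, because the $\rho_1(\gamma_j)$ have distinct eigenvalues.

Lift the image of $f_M$ from $B_M$ to $B$, and let $\fp_1=\ker(x_1:B\to\cO)$. Applying $\lambda_M$ to $f_MH_M\subset\fq_1H_M$ gives
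\[ f_MI_M\subset\fp_1I_M+\varpi^MB. \]
Each $B/\fm_B^j$ is finite. So, along a subsequence, $f_M$ and $I_M$ become constant modulo every $\fm_B^j$. In the limit we get $f_\infty\in B$ and an ideal $I\subset B$ with
\[ f_\infty I\subset\fp_1I,\qquad f_\infty\notin\fp_1,\qquad x_0(I)\ne0. \]
By Nakayama's lemma $I_{\fp_1}=0$. This is impossible, since $B$ is a domain and $I\ne0$.

So $\rho_1$ comes from an automorphic representation of $\mathbf G$. Its base change is cuspidal because $\rho_1$ is irreducible. Soluble descent finishes the proof.
\end{proof}

\section{Hypergeometric representations}\label{sec:hyp}

\subsection{Compatible systems and congruences}

Let $d\ge3$ be odd, and let $\alpha=(\alpha_1,\dots,\alpha_d)$ be non-zero elements of $\QQ/\ZZ$. Let $F=\QQ(\zeta_M)$, where $M$ is now a multiple of $4$ and of the orders of all parameters under consideration. For $b\in\frac1M\ZZ/\ZZ$, let $\chi_b$ be the $(Mb)$-th power of the $M$-th power residue symbol, and $\cK_b$ the corresponding $\lambda$-adic Kummer sheaf. Let $f:(\GG_m\setminus\{1\})^d\to\GG_m$ be the product map, and put
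\[ \cH(\alpha)=R^{d-1}f_!\Big(\bigotimes_i\cK_{\alpha_i}(1-x_i)\Big). \]

We recall some results of Katz \cite[\S8.4, \S8.17]{Kat90}. Away from $1$, the other direct images vanish. The sheaf $\cH(\alpha)$ is lisse of rank $d$ and tame on $\mathbb P^1\setminus\{0,1,\infty\}$ over $\ZZ[\zeta_M]$, away from the primes dividing $M$ and the residue characteristic of $\lambda$. It is geometrically irreducible and pure of weight $d-1$. Its local monodromy is as follows.
\begin{itemize}
\item At $0$ it is a single unipotent block.
\item At $\infty$ there is one Jordan block for each value among the $\alpha_i$, whose size is the multiplicity of that value.
\item At $1$ it is a pseudo-reflection $\gamma_1$, whose determinant has the same order as $\sum\alpha_i$.
\end{itemize}
We always assume that $\sum\alpha_i\ne0$, so that $\gamma_1$ has finite order. For $z\in\QQ\setminus\{0,1\}$, let $V(\alpha,z)_\lambda$ be the semisimplification of the fibre of $\cH(\alpha)$ at $z$. It is a representation of $G_F$ whose Frobenius traces are
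\begin{equation}\label{eq:trace}
 \sum_{x_1\cdots x_d=z}\ \prod_i\chi_{\alpha_i}(1-x_i).
\end{equation}

\begin{lemma}\label{lem:system}
\begin{enumerate}[(a)]
\item $V(\alpha,z)$ is a polarised compatible system with Hodge--Tate weights $0,\dots,d-1$. At each finite place $v$, its Frobenius-semisimplified Weil--Deligne representation is pure and independent of $\lambda$, including those $\lambda$ with the same residue characteristic as $v$.
\item If all $\alpha_i-\alpha_i'$ have $p$-power order and $\lambda\mid p$, then $V(\alpha,z)_\lambda$ and $V(\alpha',z)_\lambda$ have the same semisimplified reduction. If all $\alpha_i$ have $p$-power order, this reduction is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The fibre is a direct summand of the compactly supported cohomology of a smooth variety, so we have a weakly compatible system. The associated variation of Hodge structure is polarisable and effective of weight $d-1$, and has a unipotent monodromy block of size $d$. So all its Hodge numbers are $1$.

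By purity and \eqref{eq:trace}, the complex conjugate $\cH(-\alpha)$ of $\cH(\alpha)$ is isomorphic to $\cH(\alpha)^\vee(1-d)$. As $\cH(\alpha)$ is irreducible, the resulting pairing is symmetric or alternating. As $d$ is odd, it is symmetric. This property passes to the fibre and to its semisimplification. Finally, a pure, regular, totally odd polarised weakly compatible system is strictly pure \cite[Corollary~2.2]{PT15}, which is the last assertion of (a).

(b) The functor $Rf_!$ commutes with reduction modulo $\lambda$, and $\cK_b$ is trivial modulo $\lambda$ if $b$ has $p$-power order. This gives the first assertion. For the second, note that $f^{-1}(z)$ has $((Q-2)^d+1)/(Q-1)$ points over $\FF_Q$, in almost all characteristics. This is a polynomial in $Q$. So the cohomology of $f^{-1}(z)$ is virtually a sum of powers of $\epsilon$, and these are trivial on $G_F$ modulo $\lambda$.
\end{proof}

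\subsection{Local structure}

For $b\in\QQ/\ZZ$, let $p^k$ be the exact power of $p$ dividing its order. Put $\kappa_p(b)=0$ if $k=0$, and $\kappa_p(b)=k+\frac1{p-1}$ otherwise. Put $\kappa_p(\alpha)=\sum_i\kappa_p(\alpha_i)$.

\begin{proposition}\label{prop:local}
Let $v$ be a place of $F$ above $p$, and let $V=V(\alpha,z)$.
\begin{enumerate}[(a)]
\item If $\val_p(z)>\kappa_p(\alpha)$, then $V$ has type $(d)$ at $v$.
\item If $\val_p(z)=\kappa_p(\alpha)>0$, then $V$ has type $(1^d)$ at $v$.
\item If all $\alpha_i$ have the same $p$-primary component and $-\val_p(z)>\kappa_p(\alpha)$, then the type of $V$ at $v$ is given by the multiplicities of the $\alpha_i$.
\item If $\val_p(z)=\kappa_p(\alpha)=0$, then $V$ has type $(1^d)$ at $v$. If moreover $p\nmid M$ and $\lambda\nmid p$, the image of inertia is generated by a conjugate of $\gamma_1^{\val_p(1-z)}$.
\end{enumerate}
In case (b), and whenever the type is $(d)$, the representations $V_\lambda$ with $\lambda\mid p$ are ordinary at $v$.
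\end{proposition}

For the last assertion we need the slopes of certain exponential sums.

\begin{lemma}\label{lem:newton}
Let $Q=p^f$ and $0\le m<d$. Let $\chi_1,\dots,\chi_m$ be non-trivial characters of $\FF_Q^\times$, let $\psi$ be a non-trivial additive character, and let $a_i,b_j\in\FF_Q^\times$. The $d$ Frobenius eigenvalues attached to the sum
\[ \sum_{x_1\cdots x_d=y_1\cdots y_m}\psi\Big(\sum_ia_ix_i+\sum_jb_jy_j\Big)\prod_j\chi_j(y_j),\qquad x_i,y_j\in\FF_Q^\times, \]
have $Q$-adic valuations $c,c+1,\dots,c+d-1$ for some $c$.
\end{lemma}

\begin{proof}
Let $D=d+m-1$. By Dwork's trace formula, in the twisted form of \cite{AS93}, the eigenvalues are the reciprocal roots of
\begin{equation}\label{eq:dwork}
 \prod_{i=0}^D\det(1-Q^iT\Psi)^{(-1)^i\binom Di},\qquad\Psi=\Psi_1\cdots\Psi_f .
\end{equation}
Here $\Psi_s$ has matrix $(F_{pe-e'})_{e,e'}$, where $\sum_e F_e\,(x,y)^e$ is a product of splitting series, one in each variable. The $j$-th coefficient of a splitting series has $p$-adic valuation at least $j/(p-1)$. The indices are the exponents $(\mathbf u,\mathbf v+\eta)$ with $\mathbf u\in\NN^d$, $\min u_i=0$ and $\mathbf v\in\NN^m$. The shift $\eta\in[0,1)^m$ is determined by the $\chi_j$, and changes from one step $s$ to the next.

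Let $|e|$ be the sum of the coordinates of $e$. Rescaling the bases by $p^{|e|/(p-1)}$ turns $\Psi_s$ into $\operatorname{diag}(p^{|e|})B_s$, where $B_s$ has entries $p^{-|pe-e'|/(p-1)}F_{pe-e'}$. The coefficient $F_{pe-e'}$ is a sum over the exponents $pe-e'+j(1^d,(-1)^m)$ with non-negative coordinates. Since some $x$-coordinate of $e$ is zero, only $j\ge0$ occurs. Since $d>m$, the terms with $j>0$ contribute elements of positive valuation to $B_s$. So $B_s$ is integral, and its reduction is a principal submatrix of the tensor product of the reductions of the $d+m$ analogous matrices in one variable.

In one variable, the sum is a Gauss sum $-G$, possibly with trivial character, and $\det(1-T\Psi)=\prod_{j\ge0}(1-Q^jGT)$. By Stickelberger's theorem, these slopes are exactly those given by the diagonal factors. By the Cauchy--Binet formula, all leading principal minors of each one-variable matrix $B_s$ are therefore units. So each reduces to a product of an invertible lower triangular and an invertible upper triangular matrix.

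The tensor product has such a factorisation for the product order on $\NN^{d+m}$. Hence its principal minor on any finite downward closed set is non-zero. This applies to the sets $\{\min u_i=0,\ |\mathbf u|+|\mathbf v|\le j\}$. By Cauchy--Binet again, the slopes of $\Psi$ in \eqref{eq:dwork} are the numbers $c+|\mathbf u|+|\mathbf v|$, for a constant $c$. Their generating series is $X^c(1-X^d)/(1-X)^{d+m}$. The product \eqref{eq:dwork} multiplies this series by $(1-X)^D$, which leaves $X^c(1+X+\dots+X^{d-1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemma~\ref{lem:system}(a), we may compute types and slopes with $\lambda\nmid p$. If $\kappa_p(\alpha)=0$, then $\cH(\alpha)$ has good tame reduction at $v$. In that case (a), (c) and (d) follow from Abhyankar's lemma and the list of local monodromies. Here and below, the Weil--Deligne representation of the fibre is pure, since it comes from the local monodromy of a pure sheaf on a curve over a finite field. Two pure representations with the same semisimplification have the same type. So global semisimplification does not change the type.

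Suppose that $\kappa_p(\alpha)>0$, and work over the ring of integers $\cO'$ of a large finite extension of $F_v$. Substitute $x_i=\pi_iy_i$, where $\val_p(\pi_i)=\kappa_p(\alpha_i)$, and $\pi_i=1$ if this number is zero. Suppose that $p^k$ exactly divides the order of $\alpha_i$, with $k\ge1$. The binomial series gives
\[ (1-\pi_iy)^{1/p^{k-1}}=1-\pi_i'y+\cdots,\qquad\val_p(\pi_i')=\tfrac p{p-1}, \]
where the omitted coefficients have greater valuation. Extracting one more $p$-th root gives an \'etale cover with Artin--Schreier reduction. So $\cK_{\alpha_i}(1-\pi_iy)$ extends to a lisse sheaf on $\operatorname{Spec}\cO'[y,(1-\pi_iy)^{-1}]$. Its special fibre is an Artin--Schreier sheaf $\cL_\psi(a_iy)$ with $a_i\ne0$.

We thus have a model of $f$, which is smooth over the line with coordinate $y=z/\prod\pi_i$ with the loci $y=0$ and $z=1$ removed. It carries a lisse sheaf of rank one. The generic fibre of $R^{d-1}f_!$ is $\cH(\alpha)$. Up to a constant twist, the special fibre is Katz's hypergeometric sheaf of type $(d,m)$, where $m<d$ is the number of $i$ with $\kappa_p(\alpha_i)=0$. Its traces are the sums of Lemma~\ref{lem:newton}. By \cite[Theorem~8.4.2]{Kat90} it is lisse and pure of rank $d$ on $\GG_m$, has a single unipotent block at $0$, and maps isomorphically to $R^{d-1}f_*$. By duality, the last statement also holds on each fibre.

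Let $s$ be a geometric point of the special fibre, and $\eta$ a geometric point of the generic fibre specialising to it. By smooth base change, the isomorphism $\h^{d-1}_c(f^{-1}s)\to\h^{d-1}(f^{-1}s)$ factors as
\[ \h_c^{d-1}(f^{-1}s)\to\h_c^{d-1}(f^{-1}\eta)\to\h^{d-1}(f^{-1}\eta)\to\h^{d-1}(f^{-1}s). \]
So the first map is injective, and it is bijective since both ranks are $d$. Hence $R^{d-1}f_!$ is lisse on the model.

In case (b), $y$ is a unit. So $V_\lambda$ is potentially unramified, with slopes $c,\dots,c+d-1$ by Lemma~\ref{lem:newton}. In case (a), $\val_p(y)>0$, and Abhyankar's lemma along $y=0$ gives type $(d)$.

For (c), write $\alpha_i=b+b_i$, with $b\neq0$ of $p$-power order and $b_i$ of order prime to $p$. The substitution $x_i\mapsto1/x_i$ replaces $z$ by $1/z$. Up to a character of finite order, it replaces the sheaf by $\bigotimes\cK_{-b_i}(x_i)\otimes\cK_{\alpha_i}(1-x_i)$. The same argument now applies. The special fibre is the Kloosterman sheaf with characters $\chi_{-b_i}$, which has at $0$ one block for each value among the $b_i$.

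Finally, if the type is $(d)$, the slopes are again of the form $c,\dots,c+d-1$. For $\lambda\mid p$ the Hodge--Tate weights are $0,\dots,d-1$, so weak admissibility forces $c=0$. Each step of the slope filtration is then weakly admissible, and $V_\lambda$ is ordinary.
\end{proof}

\subsection{Changing the parameters}

Theorem~\ref{thm:lift}, Lemma~\ref{lem:system} and Proposition~\ref{prop:local} immediately give the following.

\begin{corollary}\label{cor:step}
Suppose that all $\alpha_i-\alpha_i'$ have $p$-power order, and that
\[ \kappa_p(\alpha)<\val_p(z),\qquad\kappa_p(\alpha')\le\val_p(z). \]
Suppose that, at every place not above $p$, the type of $V(\alpha',z)$ refines that of $V(\alpha,z)$. Suppose also that $V(\alpha',z)_\lambda$ is large for some $\lambda\mid p$. If $V(\alpha,z)$ is automorphic, then so is $V(\alpha',z)$.
\end{corollary}

The next lemma provides the beginning of our chains. In it, $d$ may be any integer $\ge2$ if $p=2$.

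\begin{lemma}\label{lem:start}
Let $\Sigma$ be a finite set of primes containing $p$. Assume that $p=2$, or that $d$ is odd and prime to $p$. Over any cyclotomic field containing $\mu_{4p}$ there is a cusp form $\pi$ of rank $d$ and weight zero, of type $(d)$ above $\Sigma$, whose representation $\rhobar_\pi$ in characteristic $p$ is trivial.
\end{lemma}

\begin{proof}
Let $t=(2\prod_{s\in\Sigma}s)^{2d+1}$. The elliptic curve $y^2=x(x-1)(x-t)$ has rational $2$-torsion, and potentially multiplicative reduction at all primes dividing $t$. Its $(d-1)$-st symmetric power is automorphic \cite{NT21}. This settles the case $p=2$.

Let $p$ be odd. Consider $V(\alpha,t)$, where all $\alpha_i$ are equal to $\frac12$, to $\frac12+\frac1p$, or to $\frac1p$. In all three cases $\sum\alpha_i\ne0$. By Proposition~\ref{prop:local}, the type is $(d)$ at the primes dividing $t$ and $(1^d)$ elsewhere. So these systems are large. The first is automorphic by Theorem~\ref{thm:lift} at the prime $2$, using the symmetric power. Corollary~\ref{cor:step} at $p$ gives the second, and at $2$ the third. The third has trivial reduction above $p$.
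\end{proof}

\section{Solution in characteristic $\ell$}\label{sec:sol}

We return to the notation of the introduction, and put
\[ d=N-1,\qquad z=N^Nu,\qquad\alpha^{\mathrm{Dw}}=\Big(\frac1N,\dots,\frac{N-1}N\Big). \]
Then $d$ is odd, $z$ is a unit away from $N\ell$, and $1-z=\pm d_{f_n}/q^q$. Since $\sum_{k=1}^b\varphi(p^k)(k+\frac1{p-1})=bp^b$, we have
\begin{equation}\label{eq:val}
 \val_p(z)=N\val_p(N)=\kappa_p(\alpha^{\mathrm{Dw}})\quad\text{for }p\mid N,\qquad\val_\ell(z)=-aq .
\end{equation}
By Proposition~\ref{prop:local}, $V(\alpha^{\mathrm{Dw}},z)$ has type $(1^d)$ everywhere and is ordinary at every prime dividing $N$.

\subsection{The standard representation via the Dwork family}

The variety $Y$ is a hypersurface in the torus $T=\{x_1\cdots x_N=u\}$. It is non-degenerate for its Newton polytope over $\ZZ[1/n(n-1)d_{f_n}]$. So the Gysin map $\h^i_c(Y)\to\h_c^{i+2}(T)(1)$ is bijective for $i>N-2$ and surjective for $i=N-2$ \cite{DK86}. For each prime $s$, let $V_s$ be the semisimplified kernel for $i=N-2$, in $s$-adic cohomology. These form a compatible system $V$ of representations of $G_\QQ$, unramified outside $n(n-1)d_{f_n}$. By the trace formula, $\Frob_p$ has trace $a_p$.

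\begin{proposition}\label{prop:dwork}
\begin{enumerate}[(a)]
\item $V|_{G_F}\cong V(\alpha^{\mathrm{Dw}},z)$.
\item The congruences of Theorem~\ref{thm:Q}(a) hold. The reduction of $V_\ell$ is $\thbar_n$ if $n=q+1$, and $\thbar_n\otimes\overline\epsilon$ if $n=q$.
\item Let $\lambda\mid\ell$, and suppose that all $\alpha_j-j/N$ have $\ell$-power order. Then $V(\alpha,z)_\lambda$ is irreducible on every open subgroup of $G_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Over a residue field $\FF_Q$ of $F$, regard both traces as functions of $z=N^Nu\in\FF_Q^\times$, and pair them with a multiplicative character $\chi$. From \eqref{eq:trace} we get the product of Jacobi sums $\prod_{j=1}^{N-1}J(\chi,\chi_{j/N})$. From $Y$ we get $-1$ if $\chi=1$, and $\chi(N^N)J(\chi,\dots,\chi)$, with $N$ entries, otherwise.

If $\chi=1$, both are $-1$. If $\chi\ne1=\chi^N$, both are $-g(\chi)^N/Q$, where $g$ denotes the Gauss sum. If $\chi^N\ne1$, both are $\chi(N^N)g(\chi)^N/g(\chi^N)$, by the Hasse--Davenport product formula. So the traces agree.

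(b) We let a cyclic group of order $q$ permute $q$ coordinates. The number of points is congruent modulo $\ell$ to the number of fixed points. Note that $((p-1)^q+1)/p\equiv1\bmod\ell$.

Let $n=q+1=N$, and permute the first $q$ coordinates of $Y$. The fixed points are the solutions of $x^q(1-qx)=u$. The substitution $x=-1/(qX)$ turns this into $f_n(X)=0$. Hence $N_p(f_n)\equiv\#Y(\FF_p)\equiv1+a_p$.

Let $n=q=N+1$. Consider
\[ Z=\{x\in(\FF_p^\times)^q: x_1\cdots x_q=u(x_1+\dots+x_q-1)\}. \]
The fixed points are the solutions of $x^q=u(qx-1)$, and $x=-X/q$ turns this into $f_n(X)=0$. Let $P$ and $S$ be the product and the sum of the first $N$ coordinates. The equation of $Z$ reads $x_q(P-u)=u(S-1)$. It has one non-zero solution $x_q$ if $P\ne u$ and $S\ne1$. It has $p-1$ if $P=u$ and $S=1$, and none otherwise. So
\[ \#Z=(p-1)^N-(p-1)^{N-1}-\frac{(p-1)^N-1}p+p\,\#Y(\FF_p)=\frac{(p-1)^q+1}p+1+pa_p . \]
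Hence $N_p(f_n)\equiv2+pa_p$.

In both cases, the reduction of $V_\ell$ has the same trace and the same dimension as the stated absolutely irreducible representation. By the linear independence of irreducible characters, they are isomorphic.

(c) By (a), (b) and Lemma~\ref{lem:system}(b), the reduction is a twist of $\thbar_n$. The image of $G_F$ in $S_n$ contains $A_n$, on which $\thbar_n$ is absolutely irreducible. As $A_n$ has no proper subgroup of index at most $d$, the representation $V(\alpha,z)_\lambda$ is irreducible and not induced. Its restriction to an open normal subgroup is multiplicity free, because the Hodge--Tate weights are distinct. By Clifford theory, this restriction is irreducible.
\end{proof}

\subsection{Monodromy groups}

Every member of our chains except the last will have a place of type $(d)$, and so will be large. The last member has no such place. We know its irreducibility at $\ell$, but we need it at a prime dividing $N$.

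We use the following theorem \cite[Theorem~1.4]{Kat90}. Suppose that an irreducible semisimple Lie subalgebra of $\mathfrak{sl}_d$ is normalised by a pseudo-reflection $\gamma$. If $\det\gamma=-1$, it is $\mathfrak{so}_d$ or $\mathfrak{sl}_d$. If $\det\gamma\ne\pm1$, it is $\mathfrak{sl}_d$.

\begin{proposition}\label{prop:irr}
Let $p\mid N$, and assume that $p$ is odd or that $N$ is a power of $2$. Then $V_p|_{G_F}$ is large.
\end{proposition}

\begin{proof}
Put $V'=V(\frac{d-1}2)$ and $W=V'\otimes\det V'$. The system $V'$ is self-dual, as it is pure of weight zero with rational traces. On $G_F$ it is orthogonal, because $\cH(\alpha^{\mathrm{Dw}})$ is irreducible of odd rank and self-dual up to twist.

The quadratic subfield of $K$ is ramified at some prime, and $d_{f_n}$ is odd. So some prime divides $d_{f_n}$ to an odd power. By Proposition~\ref{prop:local}(d), the image of $V'_\ell$ contains a reflection. By Proposition~\ref{prop:dwork}(c) and the theorem just quoted, the image of $W_\ell$ is Zariski dense in $\mathrm{SO}_d$.

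By theorems of Serre \cite[\S6]{LP92}, the component group and the formal character of the monodromy group do not depend on the prime. So the Zariski closure $G$ of the image of $W_p$ is connected and reductive. Its weights are $0,\pm e_1,\dots,\pm e_{(d-1)/2}$, with linearly independent $e_i$.

Let $\sigma$ be an irreducible constituent of $W_p$ over $\Qbar_p$, of dimension $k$. Its determinant is a de Rham character of $G_\QQ$ which is pure of weight zero. It has finite order, so it is trivial. Hence $G$ is semisimple, and the set of weights of $\sigma$ is symmetric. As $W_p$ is orthogonal and has no repeated weight, $\sigma$ is orthogonal. It now suffices to prove that $W_p$ is irreducible.

Choose an imaginary quadratic field $L$ in which $p$ splits. For each $\sigma$, choose a de Rham character $\psi$ of $G_L$ with $\psi\psi^c=\epsilon^{1-2k}$, whose two Hodge--Tate weights differ by more than $d$ \cite[Lemma~A.2.5]{BLGGT14}. We can take these characters to be Tate twists of a single one, $\psi_0$. If $p=2$, we also take them to be residually trivial. The representation
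\[ \tau=\sigma\otimes\Ind_{G_L}^{G_\QQ}\psi \]
is symplectic with multiplier $\epsilon^{1-2k}$. It is ordinary at $p$ and potentially unramified elsewhere. It is polarised over every imaginary CM field $F'$.

It is also large over $F'$ if $L\not\subset F'(\mu_{p^\infty})$. Indeed, $G$ is connected and semisimple with distinct weights, and $\psi/\psi^c$ is anticyclotomic of infinite order. Outside $G_L$, the eigenvalues of $\tau$ are those of $\sigma$ multiplied by two opposite numbers, and these too are generically distinct.

We claim that there is such a field $F'$ over which all the $\tau$ are automorphic. If $N$ is a power of $2$, then $\overline\tau$ is trivial over $F'=\QQ(\zeta_{2N})$, by Lemma~\ref{lem:system}(b). The claim then follows from Lemma~\ref{lem:start} and Theorem~\ref{thm:lift}.

If $p$ is odd, we use \cite[Theorem~3.1.2]{BLGGT14}. It applies to finitely many representations $G_\QQ\to\mathrm{GSp}_{2k}(\overline{\FF}_p)$ with multiplier $\overline\epsilon^{\,1-2k}$, irreducible or not. It gives a totally real field, linearly disjoint from a given number field, over which they come from ordinary self-dual cuspidal representations of weight zero. The representations constructed in its proof are Steinberg at all places above $p$; this is how their ordinarity is obtained there. Let $F'$ be the compositum of this field with a suitable imaginary quadratic field. The claim again follows from Theorem~\ref{thm:lift}.

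So over $F'$ the representation $W_p\otimes\Ind\psi_0$ is a sum of automorphic representations, one for each $\sigma$. The $\ell$-adic member of the same compatible system then has a decomposition with the same number of summands. But it is irreducible, because $W_\ell$ has dense image in $\mathrm{SO}_d$. So there is only one $\sigma$.
\end{proof}

\subsection{Automorphy}

For $b\in\QQ/\ZZ$ and a prime $s$, write $b^{(s)}$ for the $s$-primary component of $b$.

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
Choose a prime $p$ with $p^2\mid N$. If $p=2$ and $N$ is not a power of $2$, let $p'$ be an odd prime divisor of $N$. Otherwise put $p'=p$. We work over $F=\QQ(\zeta_{4N})$.

Start with $\alpha=(\frac1p,\dots,\frac1p)$. Since $p\nmid d$, we have $\sum\alpha_j\ne0$. By \eqref{eq:val},
\[ \kappa_p(\alpha)=\frac{dp}{p-1}<2N\le\val_p(z). \]
So $V(\alpha,z)$ has type $(d)$ at all primes dividing $N\ell$, and type $(1^d)$ elsewhere. It is large, and it is ordinary with trivial reduction above $p$. By Lemma~\ref{lem:start} and Theorem~\ref{thm:lift}, it is automorphic.

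We now change $\alpha$ into $\alpha^{\mathrm{Dw}}$, one prime at a time.
\begin{enumerate}[(1)]
\item For each prime $s\mid N$ other than $p$, in turn, add $(j/N)^{(s)}$ to $\alpha_j$. If $s=p'$, do this only for those $j$ for which $j/N$ has $s$-power order.
\item Replace the $p$-primary component $\frac1p$ of $\alpha_j$ by $(j/N)^{(p)}$.
\item If $p'\ne p$, add the remaining $p'$-primary components.
\end{enumerate}
All $\alpha_j$ stay non-zero. Their sum is $d/p$ before step (2), and $\frac12$ afterwards.

We check the hypotheses of Corollary~\ref{cor:step}. Before a change at a prime $s$, we have $\kappa_s(\alpha)<\val_s(z)$. Indeed, $\kappa_s(\alpha)=0$ in (1), the inequality for (2) is displayed above, and in (3) we have $\kappa_{s}(\alpha)=bs^b<bN$ with $b=\val_s(N)$. After the change we have $\kappa_s(\alpha)\le\val_s(z)$, by \eqref{eq:val}.

At a prime $s\mid N$, the type is $(d)$ until $\kappa_s(\alpha)$ reaches $\val_s(z)$, and it is $(1^d)$ from then on. At $\ell$, the type is given by the multiplicities of the $\alpha_j$, and no step makes two unequal parameters equal. At all other primes the type is $(1^d)$. So the types are refined at each step.

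Every system before the last has type $(d)$ at $p'$, and so is large. The last change is made at $p'$, and its result is large at $p'$ by Proposition~\ref{prop:irr}.

Hence $V|_{G_F}$ is automorphic. Since $V_\ell|_{G_F}$ is irreducible, soluble descent gives a cuspidal representation $\Pi$ of $\GL_d(\AAA_\QQ)$ with Galois representation $V_\ell$. It has weight zero because the Hodge--Tate weights are $0,\dots,d-1$. It is self-dual because $V_\ell^\vee\cong V_\ell(d-1)$. Properties (a) and (b) follow from local-global compatibility and Proposition~\ref{prop:dwork}(b), since $\thbar_n$ is projectively faithful on $S_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyc}]
Here $N=q-1$ and $d=q-2$. We work over $F=\QQ(\zeta_{4mN})$ and start with $\alpha=(\frac1m,\dots,\frac1m)$. We have
\[ \kappa_\ell(\alpha)=\frac{(q-2)\ell}{\ell-1}\ \text{ if }\ell\ge5,\qquad\kappa_\ell(\alpha)=\frac{5(q-2)}2\ \text{ if }\ell=3. \]
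In both cases this is less than $aq=-\val_\ell(z)$; for $\ell=3$, recall that $q\ge9$. By Proposition~\ref{prop:local}, $V(\alpha,z)$ has type $(d)$ at all primes dividing $N\ell$, and type $(1^d)$ elsewhere. It is ordinary with trivial reduction above $\ell$. By Lemma~\ref{lem:start} and Theorem~\ref{thm:lift} at $\ell$, it is automorphic.

For each prime $s\mid N$ in turn, add $(j/N)^{(s)}$ to $\alpha_j$. We end with $\alpha_j=\frac1m+\frac jN$. The sum of the parameters is always $\frac dm$ or $\frac dm+\frac12$. The hypotheses of Corollary~\ref{cor:step} are checked as in the previous proof, apart from the largeness of the last system, which we call $U$.

The number $|d_{f_n}|=q^q-N^N$ is not an $m$-th power. Otherwise, as $m\mid q$ and $N$ is even, we would have a solution of $x^m+y^m=w^2$ in non-zero coprime integers, and there is none for $m\ge4$ \cite{DM97}. So $\val_s(1-z)$ is not divisible by $m$ for some prime $s\mid d_{f_n}$. By Proposition~\ref{prop:local}(d), for $\lambda\mid\ell$ the image of $U_\lambda$ contains a pseudo-reflection of determinant different from $\pm1$. By Proposition~\ref{prop:dwork}(c), its Zariski closure contains $\SL_d$.

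The semisimple rank of the monodromy group is independent of $\lambda$ \cite[Theorem~3.19, Remark~3.22]{Hui13}. A connected semisimple subgroup of $\SL_d$ of rank $d-1$ is all of $\SL_d$. So every $U_\lambda$ is large, and $U$ is automorphic over $F$.

Fix $\lambda\mid\ell$. The group $\Gal(F/\QQ(\zeta_m))$ permutes the $\alpha_j$, so by \eqref{eq:trace} it fixes the isomorphism class of $U_\lambda$. Hence the projectivisation of $U_\lambda$ extends to $G_{\QQ(\zeta_m)}$. By Tate's theorem that $\h^2(G_{\QQ(\zeta_m)},\QQ/\ZZ)=0$, this extension has a linear lift $\rho$ with determinant of finite order. On $G_F$, the representation $\rho$ is a twist of $U_\lambda(\frac{d-1}2)$ by a character of finite order. So $\rho$ is automorphic, by soluble descent \cite[Proposition~6.5.13]{ACC23}.

The projectivisations of $\rhobar$ and $\thbar_n$ agree on $G_F$, where they are irreducible and primitive. They therefore agree on $G_{\QQ(\zeta_m)}$. After twisting $\rho$ by a character of finite order, we have $\rhobar\cong\thbar_n$.
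\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Proposition~\ref{prop:dwork}(b), the given data determine the characteristic polynomial of $\Frob_p$ on $\thbar_n$. They therefore determine its characteristic polynomial on the permutation module $\FF_\ell^n$, and hence the cycle type of its $\ell$-regular part. For $n=\ell$ or $n=\ell+1$, the only elements of $S_n$ of order divisible by $\ell$ are the $\ell$-cycles.
\end{proof}

\end{document}
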